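\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\cdet}{cdet}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Four}{Four}
\newcommand{\CC}{\mathbb C}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathsf E}
\newcommand{\sD}{\mathsf D}
\newcommand{\sW}{\mathsf W}
\newcommand{\sF}{\mathsf F}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
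\newtheorem{Remark}[Theorem]{Remark}

\title{Quantum Separation of Variables\\ for $\gl_M$ Gaudin Models and Hitchin Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We separate variables in the quantum Gaudin model of $\gl_M$, for every $M$ and for singularities of any order. That is, we construct canonically conjugate pairs of operators, each of which satisfies the equation of Talalaev's quantum spectral curve. For the model with a double pole at infinity, these operators and the Casimirs generate the whole skew field of observables. As an application we prove a $(\gl_M,\gl_N)$-duality between quantum Gaudin models with a ramified irregular singularity. Finally, we separate variables in the quantum $GL_M$ Hitchin system on any curve of genus at least two. This proves a conjecture of Enriquez and Rubtsov.

\medskip\noindent
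\emph{Key words:} Gaudin models; separation of variables; dualities; Hitchin systems
\end{abstract}

\section{Introduction}

Let $z_1,\dots,z_n$ be distinct complex numbers and $\Lambda$ a complex $M\times M$ matrix. Take $n$ commuting copies $\E^{(i)}_{ab}$ of the standard generators of $\gl_M$, with commutators scaled by $\hbar$. The Hamiltonians of the quantum Gaudin model are the coefficients of Talalaev's \emph{quantum spectral curve} \cite{Ta}
\[
\sD=\cdet\big(p-\LL(z)\big),\qquad p=\hbar\partial_z,\qquad
\LL_{ab}(z)=\Lambda_{ab}+\sum_{i=1}^n\frac{\E^{(i)}_{ab}}{z-z_i}.
\]
The same formula applies when $\LL(z)$ has poles of higher order, that is, to models with irregular singularities \cite{FFT}.

Vicedo and Young \cite{VY}, extending \cite{MTV1}, realised a $\gl_M$ model and a $\gl_N$ model of this kind in one Weyl algebra. They proved that the two quantum spectral curves agree once the roles of $z$ and $p$ are exchanged. (See \cite{CL} for superalgebras.) Such a duality suggests that the Lax matrix is auxiliary, and that the quantum system can be rebuilt from the shape of the operator $\sD$ alone.

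In classical mechanics this is true, and it is known as \emph{separation of variables} \cite{AHH,Ge,Sc,Sk2}. The poles $(x_i,y_i)$ of a normalised eigenvector of $\LL(z)$ are Darboux coordinates. The Hamiltonians are recovered by asking the spectral curve to pass through these points.

Sklyanin quantised this construction for $M=2$ \cite{Sk1}. Ribault \cite{Ri} obtained the case $M=3$ as a limit of Sklyanin's result for the Yangian \cite{Sk3}. For general $M$, the operator $\sD$ was proposed as the separated equation in \cite{CF,CT}, and it is known to describe the spectrum \cite{MTV2}. To our knowledge, however, the quantum separated variables have not been constructed in any Gaudin model with $M\geq4$. The closest results concern spin chains. Smirnov \cite{Sm} found conjugate pairs for $U_q(\widehat{\mathfrak{sl}}_M)$, leaving aside the separated equation and completeness. Separated bases in particular representations are studied in \cite{GLS,MN,RV}.

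In this paper we solve the problem for all $M$. The results are as follows.
\begin{enumerate}[(a)]
\item Consider a $\gl_M$ Gaudin model with poles of any order, in any realisation with a classical limit whose Lax matrix has a cyclic vector. Then the classical separated variables have a canonical quantisation, with
\[
[x_i,x_j]=[y_i,y_j]=0,\qquad [x_i,y_j]=\hbar\delta_{ij},\qquad \sD\big|_{z=x_i,\ p=y_i}=0.
\]
See Theorem~\ref{thm:sov}, where the ordering in the last equation is specified.
\item Under a genericity condition, the symmetric functions of the $(x_i,y_i)$ are rational expressions in the coefficients of $\LL(z)$. For the algebras of observables of \cite{VY}, every observable is in turn a rational expression in these and in central elements. See Theorem~\ref{thm:complete}, which also covers $\Lambda=0$.
\item Let $M$ and $N$ be coprime. The $\gl_M$ model with $\sD=p^M-z^N+\cdots$ and the $\gl_N$ model with $\sD=p^N-z^M+\cdots$ have isomorphic algebras of gauge invariant observables. Their quantum spectral curves are Fourier transforms of each other. See Theorem~\ref{thm:dual}. These models have a ramified singularity at infinity, so they lie outside the setting of \cite{CL,VY}.
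\item Let $X$ be a curve of genus $\gamma\geq2$ and $g=M^2(\gamma-1)+1$. The quantum $GL_M$ Hitchin system of $X$ is birationally isomorphic to a system of $g$ identical particles on $X$, each of which obeys the oper equation. See Theorem~\ref{thm:hitchin}. This was conjectured by Enriquez and Rubtsov \cite{ER2}, who checked the analogous statement for rank two on the projective line.
\end{enumerate}
All of these are statements about algebras of observables. We do not discuss Hilbert spaces, or bases in finite-dimensional representations.

One observation drives the proof of (a). Let $\phi_1,\dots,\phi_M$ be the cofactors of the last column of $p-\LL(z)$. Classically, their common zeros are the points $(x_i,y_i)$. Adding numbers to the last column produces another Gaudin model, so \emph{every} member of the family
\[
\lambda_0\sD+\lambda_1\phi_1+\dots+\lambda_M\phi_M,\qquad \lambda\in\CC^{M+1},
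\]
has commuting coefficients. We impose the equations $\phi_a=0$ in several independent copies of $(z,p)$, and show that this commutativity forces them to stay consistent after quantisation. No commutator of higher order operators has to be computed. (Pencils of commuting families play a related role in the classical bi-Hamiltonian theory \cite{FP}.)

Section~\ref{sec:models} introduces the models and Section~\ref{sec:cl} collects the classical facts we need. We prove (a) and (b) in Section~\ref{sec:q}, and (c) in Section~\ref{sec:dual}. Apart from standard algebra and geometry, these sections use only Talalaev's theorem. Section~\ref{sec:hitchin} proves (d) by an independent argument. It follows an idea of Frenkel \cite{Fr}, discussed for rank two and higher genus in \cite{DT,Te}: separation of variables should compare the Drinfeld--Laumon and Beilinson--Drinfeld constructions of automorphic sheaves. There we take the Hecke property proved in \cite{BD,BT} as an input.

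\section{Gaudin models with irregular singularities}\label{sec:models}

\subsection{Lax matrices and their realisations}

Fix $M\geq2$, distinct points $z_1,\dots,z_n\in\CC$ with $n\geq0$, and positive integers $\tau_1,\dots,\tau_n,\tau_\infty$. Put
\[
\D=\sum_{i=1}^n\tau_i\cdot z_i+\tau_\infty\cdot\infty,\qquad
\chi(z)=\prod_{i=1}^n(z-z_i)^{\tau_i},\qquad
\gl_M^\D=\varepsilon\gl_M[\varepsilon]/\varepsilon^{\tau_\infty}\oplus\bigoplus_{i=1}^n\gl_M[\varepsilon]/\varepsilon^{\tau_i}.
\]
Write $\E^{(x)}_{ab[r]}$ for $\E_{ab}\varepsilon^r$ in the summand attached to the point $x$. Let $U_\hbar$ be the $\CC[\hbar]$-algebra generated by $\gl_M^\D$ with relations $\mathsf{XY}-\mathsf{YX}=\hbar[\mathsf X,\mathsf Y]$. The Lax matrix has entries
\[
\LL_{ab}(z)=\sum_{i=1}^n\sum_{r=0}^{\tau_i-1}\frac{\E^{(z_i)}_{ab[r]}}{(z-z_i)^{r+1}}-\sum_{r=1}^{\tau_\infty-1}\E^{(\infty)}_{ab[r]}z^{r-1}.
\]
For $\tau_\infty=2$ it is the transpose of the Lax matrix of \cite{VY}, up to the sign of the central generators at infinity. It satisfies
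\begin{equation}\label{rel}
[\LL_{ab}(z),\LL_{cd}(w)]=\frac{\hbar}{z-w}\Big(\delta_{bc}\big(\LL_{ad}(w)-\LL_{ad}(z)\big)-\delta_{ad}\big(\LL_{cb}(w)-\LL_{cb}(z)\big)\Big).
\end{equation}

\begin{Definition}
A \emph{realisation} is a homomorphism of $\CC[\hbar]$-algebras $U_\hbar\to\A$, where $\A$ is a Noetherian domain in which $\hbar\neq0$, and $\A_0=\A/\hbar\A$ is a finitely generated commutative domain.
\end{Definition}

Examples are the \emph{universal} realisation $\A=U_\hbar$ and the Weyl algebra realisations of \cite{VY}, with $\hbar$ restored. A realisation for $\D$ is also one for any larger value of $\tau_\infty$.

Let $F=\Frac\A$ be the skew field of fractions. Since $\A$ is a Noetherian domain, $\bigcap_r\hbar^r\A=0$, so $F$ carries the $\hbar$-adic valuation. Denote its valuation ring by $\OO$, the residue field by $\Bbbk=\Frac\A_0$, and the completions by $\hat\OO\subset\hat F$. A bar denotes reduction modulo $\hbar$. Tensor products of $\CC[\hbar]$-algebras are taken over $\CC[\hbar]$.

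\subsection{The quantum spectral curve and its cofactors}

Let $W$ be the algebra generated by $\CC[\hbar][z,\chi^{-1}]$ and $p=\hbar\partial_z$. The \emph{coefficients} of an element of $W\otimes\A$ are its coordinates in a $\CC[\hbar]$-basis of $W$.

Put $\MM=p-\LL(z)$. Letting $w\to z$ in \eqref{rel} gives $[\MM_{ab},\MM_{cd}]=[\MM_{cb},\MM_{ad}]$, so $\MM$ is a Manin matrix \cite{CF}. Equivalently, if $\xi_1,\dots,\xi_M$ are Grassmann variables, the elements $\psi_b=\sum_a\xi_a\MM_{ab}$ anticommute. Define $\sD=\cdet\MM$ and the row of cofactors $\phi=(\phi_1,\dots,\phi_M)$ by
\[
\psi_1\cdots\psi_M=\sD\,\xi_1\cdots\xi_M,\qquad \psi_1\cdots\psi_{M-1}\xi_a=\phi_a\,\xi_1\cdots\xi_M.
\]
The operator $\sD$ is monic of order $M$ in $p$. The $\phi_a$ have order less than $M$ and involve only the first $M-1$ columns of $\LL$. Let $e$ be the row vector $(0,\dots,0,1)$.

\begin{Lemma}\label{lem:cof}\leavevmode
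\begin{enumerate}[$(i)$]
\item We have $\phi\,\MM=\sD\,e$.
\item Let $q\in GL_M(\CC)$ satisfy $eq=e$. Replacing $\LL$ by $q\LL q^{-1}$ leaves $\sD$ unchanged and replaces $\phi$ by $\phi q^{-1}$.
\item For every $\lambda\in\CC^{M+1}$, the coefficients of $\phi_\lambda=\lambda_0\sD+\sum_a\lambda_a\phi_a$ commute with one another.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $(i)$, expand the last factor of $\psi_1\cdots\psi_{M-1}\psi_b$. This product vanishes for $b<M$.

For $(ii)$, put $\xi'=\xi q$ and $\psi'=\xi'\MM$. The new row $\psi$ is $\psi'q^{-1}$. The product of its first $M-1$ entries is $(\det q)^{-1}\psi'_1\cdots\psi'_{M-1}$, and similarly for all $M$ entries. Now use $\xi=\xi'q^{-1}$ and $\xi'_1\cdots\xi'_M=(\det q)\,\xi_1\cdots\xi_M$.

For $(iii)$ we use Talalaev's theorem in the form given in \cite{CM,CT}: the coefficients of
\[
\cdet\Big(\delta_{ab}\partial_z+\sum_{r\geq0}(\E_{ab}\otimes t^{-r-1})z^r\Big)
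\]
commute in $U(t^{-1}\gl_M[t^{-1}])$. For any solution of \eqref{rel}, the Taylor coefficients of $-\hbar^{-1}\LL(z)$ at a regular point satisfy the relations of $t^{-1}\gl_M[t^{-1}]$. Hence $\cdet(p-\LL(z))$ has commuting coefficients. Adding the numbers $\lambda_1,\dots,\lambda_M$ to the last column of $\MM$ preserves \eqref{rel}, and turns $\sD$ into $\phi_\lambda$ with $\lambda_0=1$. The required identities are homogeneous polynomials in $\lambda$, so they hold for all $\lambda$.
\end{proof}

Fix a basis of $W$ and write $P_w$ for the coefficient of a basis element $w$ in $P$. The terms in $\lambda_0\lambda_a$ of $(iii)$ give
\begin{equation}\label{pol}
[\sD_w,\phi_{a,w'}]=[\sD_{w'},\phi_{a,w}].
\end{equation}

\section{Classical separation of variables}\label{sec:cl}

For a matrix $L$ with commuting entries, let $K(L)$ be the determinant with rows $e,eL,\dots,eL^{M-1}$. Put
\[
B(z)=K\big(\bar\LL(z)\big)\in\Bbbk[z,\chi^{-1}].
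\]
We call the realisation \emph{cyclic} if $B\neq0$. This can be arranged by a constant change of basis whenever $\bar\LL(z)$ has a cyclic vector, for example when its eigenvalues are distinct. Let $g$ be the number of zeros of $B$ outside $\{z_1,\dots,z_n\}$, counted with multiplicity over an algebraic closure of $\Bbbk$. We assume $g\geq1$, since otherwise there is nothing to separate.

The \emph{classical separated variables} are the common zeros $(z,p)$ of $\bar\phi_1,\dots,\bar\phi_M$ with $\chi(z)\neq0$. At such a point $\bar\LL(z)$ has an eigenvector with eigenvalue $p$ and last component zero. Recall that a \emph{syzygy} of elements $f_\alpha$ of a commutative ring is a tuple $(a_\alpha)$ with $\sum f_\alpha a_\alpha=0$.

\begin{Lemma}\label{lem:cl}
Suppose that the realisation is cyclic.
\begin{enumerate}[$(i)$]
\item The ideal $(\bar\phi_1,\dots,\bar\phi_M)$ of $\Bbbk[z,\chi^{-1},p]$ defines a finite scheme. Its length over a point $z=x$ is the multiplicity of $x$ as a zero of $B$.
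\item The syzygies of the $\bar\phi_a$ are generated by the first $M-1$ columns of $\bar\MM$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Since $\bar\phi\,p=\bar\phi\bar\LL+\bar\sD e$, the ideal is the direct sum of $(\bar\sD)$ and $\sum_a\bar\phi_a\Bbbk[z,\chi^{-1}]$. The quotient is therefore the cokernel of the $M\times M$ matrix of coefficients of $1,p,\dots,p^{M-1}$ in the $\bar\phi_a$. Now $\bar\phi$ is the last row of the adjugate of $p-\bar\LL$. So the coefficient of $p^{M-1-j}$ in $\bar\phi$ is $e\bar\LL^j$ plus a combination of the $e\bar\LL^i$ with $i<j$. The determinant of the matrix is thus $\pm B$, which proves $(i)$.

Up to sign, the $\bar\phi_a$ are the maximal minors of an $M\times(M-1)$ matrix. By $(i)$ they vanish in codimension two. So $(ii)$ is the Hilbert--Burch theorem \cite[Theorem~20.15]{Ei}.
\end{proof}

We shall also use that the maximal minors of an $M\times(M-1)$ matrix of indeterminates generate a prime ideal of codimension two \cite{BV}. At the generic point of its zero set the matrix has rank $M-2$.

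\begin{Lemma}\label{lem:simple}
In the universal realisation with $\tau_\infty\geq3$, the $g$ zeros of $B$ are simple.
\end{Lemma}

\begin{proof}
The set $\{K(L)=0\}$ is the image of the irreducible variety of pairs $(L,p)$ for which the first $M-1$ columns of $p-L$ are dependent. So $K$ is a power of an irreducible polynomial. If the only non-zero entries of $L$ are $L_{a+1,a}=b_a$, then $K=\pm b_1b_2^2\cdots b_{M-1}^{M-1}$. Hence $K$ is irreducible.

We may take the entries of $\bar\LL(z)$ as coordinates in place of the $\E^{(\infty)}_{ab[1]}$. It follows that $B$ is irreducible in $\A_0[z,\chi^{-1}]$, and so it has no repeated factor in $\Bbbk[z,\chi^{-1}]$.
\end{proof}

\section{Quantum separation of variables}\label{sec:q}

\subsection{Lifting syzygies}

Let $R$ be a $\CC[\hbar]$-algebra without $\hbar$-torsion such that $R_0=R/\hbar R$ is commutative. Let $J=\sum f_\alpha R$ be a finitely generated right ideal, and $J_0$ its image in $R_0$. Call a syzygy of the $\bar f_\alpha$ \emph{liftable} if for every $r$ it has a lift $(b_\alpha)$ with $\sum f_\alpha b_\alpha\in\hbar^rR$. The liftable syzygies form an $R_0$-module. We need the following version of the usual criterion for flatness.

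\begin{Lemma}\label{lem:lift}
Suppose that every syzygy becomes liftable after multiplication by some element of $R_0$ which is not a zero divisor modulo $J_0$. Then
\begin{equation}\label{flat}
\hbar^rc\in J\quad\Longrightarrow\quad\bar c\in J_0\qquad(c\in R,\ r\geq0),
\end{equation}
and every syzygy is liftable.
\end{Lemma}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Let $\hbar^rc=\sum f_\alpha a_\alpha$ with $r\geq1$. Then $(\bar a_\alpha)$ is a syzygy. Choose $t\in R$, with $\bar t$ not a zero divisor modulo $J_0$, and $b_\alpha\equiv a_\alpha t$ modulo $\hbar$, such that $\sum f_\alpha b_\alpha=\hbar^{r+1}c'$. Then
\[
\hbar^{r-1}(ct-\hbar c')=\sum f_\alpha\,\hbar^{-1}(a_\alpha t-b_\alpha)\in J.
\]
By induction $\bar c\bar t\in J_0$, so $\bar c\in J_0$.

For the last claim, suppose that $\sum f_\alpha a_\alpha=\hbar^rc$ with $r\geq1$. By \eqref{flat}, $c\equiv\sum f_\alpha d_\alpha$ modulo $\hbar$ for some $d_\alpha$. Replacing $a_\alpha$ by $a_\alpha-\hbar^rd_\alpha$ improves the lift by one order.
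\end{proof}

\subsection{Two copies of the spectral parameter}

Let $W_k$ be the algebra $W^{\otimes k}$ with the differences $z^{(i)}-z^{(j)}$, $i\neq j$, inverted. Here a superscript $(i)$ refers to the $i$th copy of $W$. The operators $\phi^{(i)}_a\in W_k\otimes\A$ have their coefficients in the same algebra $\A$, so those with different $i$ need not commute.

\begin{Proposition}\label{prop:two}
Let $\tau_\infty\geq3$ and $R=W_2\otimes U_\hbar$. For the $2M$ elements $\phi^{(1)}_a,\phi^{(2)}_a$ of $R$, every syzygy is liftable.
\end{Proposition}

\begin{proof}
Put $X_i=p^{(i)}-\bar\LL(z^{(i)})$. Since $z^{(1)}-z^{(2)}$ is invertible, the entries of $X_1$ and $X_2$ can be taken as coordinates in place of the $\E^{(\infty)}_{ab[1]}$ and $\E^{(\infty)}_{ab[2]}$. Thus $R_0=\CC[X_1]\otimes_\CC\CC[X_2]\otimes_\CC R'$ for a domain $R'$. Let $I_i\subset R_0$ be the ideal generated by the $\bar\phi^{(i)}_a$. These are generic determinantal ideals in disjoint sets of variables. Hence $J_0=I_1+I_2$ is prime and $I_1\cap I_2=I_1I_2$.

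By the Hilbert--Burch theorem, the syzygies involving a single value of $i$ are generated by the first $M-1$ columns of $X_i$. They lift exactly, by Lemma~\ref{lem:cof}$(i)$. Modulo these, the module of syzygies is identified with $I_1\cap I_2$ by
\[
(s,s')\longmapsto\sum_a\bar\phi^{(1)}_as_a=-\sum_a\bar\phi^{(2)}_as'_a.
\]
So the liftable syzygies correspond to an ideal $I'\subset I_1I_2$. By Lemma~\ref{lem:cof} we have
\[
\phi_\lambda=\sum_a\phi_a(\lambda_a+\lambda_0\MM_{aM}),\qquad
\phi^{(1)}_\lambda\phi^{(2)}_\lambda-\phi^{(2)}_\lambda\phi^{(1)}_\lambda=0.
\]
Therefore $\bar\phi^{(1)}_\lambda\bar\phi^{(2)}_\lambda\in I'$ for all $\lambda\in\CC^{M+1}$.

By Lemma~\ref{lem:lift}, it is enough to show that $I'=I_1I_2$ after localisation at $J_0$. Let $\kappa$ be the residue field at $J_0$ and $N_i=I_i\otimes_{R_0}\kappa$. By Nakayama's lemma, it is enough to show that the tensors $\bar\phi^{(1)}_\lambda\otimes\bar\phi^{(2)}_\lambda$ span $N_1\otimes_\kappa N_2$.

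The space $N_i$ is the quotient of $\kappa^M$ by the first $M-1$ columns of $X_i$, so it has dimension two. Let $v_i$ be the last column of $X_i$. The class of $\bar\phi^{(i)}_\lambda$ is $\pi_i(\lambda)$, where
\[
\pi_i\colon\kappa^{M+1}\to N_i,\qquad \lambda\mapsto(\lambda_1,\dots,\lambda_M)+\lambda_0v_i.
\]
Both maps are surjective. Their kernels differ: the vector $(1,-v_1)$ lies in $\ker\pi_1$, but not in $\ker\pi_2$, because the entries of $v_1$ are algebraically independent over the subfield of $\kappa$ generated by $X_2$.

Let $\beta$ be a bilinear form on $N_1\times N_2$ with $\beta(\pi_1\lambda,\pi_2\lambda)=0$ for all $\lambda\in\CC^{M+1}$. Then $\beta(\pi_1\,\cdot\,,\pi_2\,\cdot\,)$ is an alternating form on $\kappa^{M+1}$. Its radical contains $\ker\pi_1+\ker\pi_2$, which has codimension at most one. An alternating form has even rank, so this one is zero. Hence $\beta=0$, as required.
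\end{proof}

\subsection{Separated variables}

Let $\sW_g$ be the opposite algebra of $W_g$. Write $w^{[i]}$ for $w^{(i)}$ regarded as an element of $\sW_g$, and put $x_i=z^{[i]}$, $y_i=p^{[i]}$. Then
\[
[x_i,x_j]=[y_i,y_j]=0,\qquad[x_i,y_j]=\hbar\delta_{ij},\qquad\big(p^kf(z)\big)^{[i]}=f(x_i)y_i^k.
\]
In other words $y_i=-\hbar\partial_{x_i}$, and $w^{[i]}$ is the formal adjoint of $w$ in the variable $x_i$. As in the classical theory, only symmetric functions of the pairs $(x_i,y_i)$ can be observables. So we look for a homomorphism of $\CC[\hbar]$-algebras $\sigma\colon\sW_g^{S_g}\to\hat\OO$.

Given $\sigma$ and $P=\sum_\alpha w_\alpha a_\alpha\in W\otimes\hat\OO$, define the substitution from the left
\[
P^{[i]}=\sum_\alpha w^{[i]}_\alpha\otimes a_\alpha\in\sW_g\otimes_\sigma\hat\OO.
\]
We say that $P$ \emph{vanishes at the separated variables} if $P^{[i]}=0$ for all $i$. The Vandermonde matrix of the $x_i$ is invertible, and $\sW_g^{S_g}$ is a direct summand of $\sW_g$. So this condition is equivalent to the following identities in $\hat\OO$:
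\begin{equation}\label{sep}
\sum_\alpha\sigma\Big(\sum_{i=1}^gx_i^mw_\alpha^{[i]}\Big)a_\alpha=0,\qquad m\geq0.
\end{equation}
The definition extends to $W\otimes\hat F$ by inverting $\hbar$. Such operators $P$ form a right ideal, since $(Pwa)^{[i]}=w^{[i]}P^{[i]}a$.

\begin{Theorem}\label{thm:sov}
For every cyclic realisation, the $g$ zeros of $B$ are simple, and there is a unique homomorphism of $\CC[\hbar]$-algebras
\[
\sigma\colon\sW_g^{S_g}\longrightarrow\hat\OO
\]
such that $\phi_1,\dots,\phi_M$ vanish at the separated variables. The quantum spectral curve vanishes there too:
\[
\sD^{[i]}=0,\qquad i=1,\dots,g.
\]
Modulo $\hbar$, the map $\sigma$ is evaluation at the classical separated variables, and it is injective.
\end{Theorem}

\begin{proof}
Assume first that the zeros of $B$ are simple. Let $R=W_g\otimes\OO$ and $J=\sum_{i,a}\phi^{(i)}_aR$. The ring $R_0$ is a localisation of the tensor product over $\Bbbk$ of $g$ copies of $\Bbbk[z,\chi^{-1},p]$. Over a field, a tensor product of resolutions is a resolution. So the syzygies of the $\bar\phi^{(i)}_a$ are generated by those involving a single $i$, together with the Koszul syzygies of the pairs $\bar\phi^{(i)}_a,\bar\phi^{(j)}_b$ with $i\neq j$.

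Those of the first kind lift by Lemmas~\ref{lem:cl}$(ii)$ and~\ref{lem:cof}$(i)$. For the second kind, increase $\tau_\infty$ if necessary and apply Proposition~\ref{prop:two}, followed by the homomorphism $W_2\otimes U_\hbar\to R$ onto the copies $i$ and $j$. Thus \eqref{flat} holds.

It follows that $Q_r=R/(J+\hbar^rR)$ is filtered by powers of $\hbar$ with $r$ successive quotients, each isomorphic to $R_0/J_0$. By Lemma~\ref{lem:cl}$(i)$, the spectrum of $R_0/J_0$ consists, over the algebraic closure of $\Bbbk$, of $g!$ reduced points. These are the orderings of the classical separated variables, and $S_g$ permutes them simply transitively. Hence $(R_0/J_0)^{S_g}=\Bbbk$. Taking $S_g$-invariants is exact, so the natural map
\[
\OO/\hbar^r\OO\longrightarrow Q_r^{S_g}
\]
is bijective for every $r$.

For $w\in W_g^{S_g}$ there is therefore a unique $\sigma(w)\in\hat\OO$ with $w\equiv\sigma(w)$ in every $Q_r$. Since $J$ is a right ideal and $W_g$ commutes with $\OO$,
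\[
ww'\equiv\sigma(w)w'=w'\sigma(w)\equiv\sigma(w')\sigma(w).
\]
So $\sigma$ is a homomorphism on the opposite algebra $\sW_g^{S_g}$. If $P$ is one of the $\phi_a$, or $\sD=\sum_a\phi_a\MM_{aM}$, then $\sum_iP^{(i)}(z^{(i)})^m\in J$. This gives \eqref{sep}. The case $r=1$ gives the description of $\sigma$ modulo $\hbar$. The kernel of that reduction is a proper Poisson ideal in the ring of functions on a connected symplectic variety, so it is zero.

Let $\sigma'$ be another such homomorphism. Then $\sW_g\otimes_{\sigma'}\hat\OO$ is a right $R$-module in which $J$ annihilates $1\otimes1$. Hence $\sigma'(w)\equiv\sigma(w)$ modulo every power of $\hbar$, and $\sigma'=\sigma$.

It remains to show that the zeros of $B$ are always simple. Take $\tau_\infty\geq3$ and let $Y=(\gl_M^\D)^*$. By Lemma~\ref{lem:simple} the theorem holds in the universal realisation. In particular, the classical separated variables have canonical Poisson brackets on a dense open subset of $Y$.

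A cyclic realisation defines a Poisson map $\mu\colon\operatorname{Spec}\A_0\to Y$. Choose a general smooth point $a$ of $\operatorname{Spec}\A_0$. Surround the $g$ zeros of $B$ at $a$ by small discs avoiding the $z_i$. Near $\mu(a)$ in $Y$, the part of the scheme $\{\bar\phi=0\}$ over these discs has constant length $g$, by the proof of Lemma~\ref{lem:cl}$(i)$. It thus defines a holomorphic map $\nu$ to the Hilbert scheme of $g$ points of $\CC^2$, which is a connected symplectic manifold \cite{Na}. The map $\nu$ is Poisson on a dense subset, hence everywhere. So $\nu\circ\mu$ is a Poisson map to a symplectic manifold, and is therefore a submersion at $a$. Its image then contains $g$-tuples with distinct $z$-coordinates. This proves that the zeros of $B$ are simple.
\end{proof}

Being injective modulo $\hbar$, the map $\sigma$ extends to an embedding of $\sF_g=(\Frac\sW_g)^{S_g}$ in $\hat F$ which preserves valuations.

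Let $u_1,\dots,u_g\in W$ be linearly independent modulo $\hbar$. Then $\det(\bar u_\alpha^{[i]})\neq0$, so for $w\in W$ the linear system
\begin{equation}\label{H}
w^{[i]}=\sum_{\alpha=1}^gu_\alpha^{[i]}H_\alpha(w),\qquad i=1,\dots,g,
\end{equation}
has a unique solution in $\Frac\sW_g$. The elements $H_\alpha(w)$ lie in $\sF_g$ and have non-negative valuation. They are the separated Hamiltonians of Enriquez--Rubtsov \cite{ER1} and Babelon--Talon \cite{BaT}.

\begin{Corollary}\label{cor:H}
If $\sum_\alpha u_\alpha h_\alpha+\sum_\beta w_\beta c_\beta$ vanishes at the separated variables, where $w_\beta\in W$ and $h_\alpha,c_\beta\in\hat F$, then $h_\alpha=-\sum_\beta\sigma(H_\alpha(w_\beta))c_\beta$.
\end{Corollary}

\begin{proof}
Substitute \eqref{H} in the equations $P^{[i]}=0$, read in $\Frac\sW_g\otimes_{\sF_g}\hat F$. Then multiply on the left by the inverse of the matrix $(u_\alpha^{[i]})$.
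\end{proof}

\begin{Remark}
For $M=2$ we have $\phi=(\LL_{21}(z),\,p-\LL_{11}(z))$. So the $x_i$ are the operator zeros of $\LL_{21}$, and $y_i=\LL_{11}(x_i)$ with $x_i$ placed on the left. This is Sklyanin's construction \cite{Sk1}.
\end{Remark}

\subsection{Completeness}

We next show that under a degree condition no completion is needed, and that the Lax matrix can then be reconstructed. The condition is that
\begin{equation}\label{deg}
\phi_a=\sum_{k=0}^{M-1}p^kv_k(z)\phi_{ka}(z),\qquad\phi_{ka}\in\A[z],\qquad\deg\phi_{ka}\leq d_k,\qquad\sum_kd_k=g,
\end{equation}
for some units $v_k$ of $\CC[z,\chi^{-1}]$ and integers $d_k\geq0$. In that case let $u_1,\dots,u_g$ be the operators $p^kv_kz^j$ with $0\leq j<d_k$, and let $C_{ka}$ be the coefficient of $z^{d_k}$ in $\phi_{ka}$. Write $I=\sum_a\phi_a(W\otimes F)$.

\begin{Proposition}\label{prop:rat}
Consider a cyclic realisation satisfying \eqref{deg}.
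\begin{enumerate}[$(i)$]
\item The elements $1,z,\dots,z^{g-1}$ form a basis of $(W\otimes F)/I$ over $F$. The coordinates of $z^g$ and of $p$ in this basis generate the skew field $\sigma(\sF_g)$ over $\CC(\hbar)$. In particular $\sigma(\sF_g)\subset F$.
\item The matrix $C$ is invertible over $F$, and $\phi C^{-1}$ has coefficients in $\sigma(\sF_g)$.
\item The coefficients of $\LL$ lie in the skew field generated over $\CC(\hbar)$ by those of $\phi$ and $\sD$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The matrix $\Phi=(\phi_{ka})$ is injective on $F[z]^M$, because $\det\bar\Phi\neq0$. For each $l$ it maps columns of degree at most $l$ into columns whose $k$th entry has degree at most $l+d_k$, with cokernel of dimension $g$. So its cokernel on $F[z]^M$ has dimension at most $g$, and the same holds after inverting $\chi$. Since $\sD\in I$ is monic of order $M$, we get $\dim(W\otimes F)/I\leq g$.

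Every element of $I$ vanishes at the separated variables. Apply Corollary~\ref{cor:H} with $1,z,\dots,z^{g-1}$ in place of the $u_\alpha$, and denote the corresponding solution of \eqref{H} by $H'_\alpha(w)$. It shows that these powers are independent modulo $I$, so they form a basis. It also shows that the coordinates of $w\in W$ are the $\sigma(H'_\alpha(w))$. The $H'_\alpha(z^g)$ are, up to sign, the elementary symmetric functions of the $x_i$, and
\[
\sum_ix_i^my_i=\sum_\alpha\Big(\sum_ix_i^{m+\alpha-1}\Big)H'_\alpha(p).
\]
The left hand sides span the rational vector fields on $\CC^g/S_g$ over the rational functions. This proves $(i)$.

The polynomial $\det\bar\Phi$ has $g$ zeros and degree at most $g$. So its top coefficient $\det\bar C$ is non-zero, and $C$ is invertible. The entries of $\phi C^{-1}$ lie in $I$ and have the form $p^kv_kz^{d_k}+\sum u_\alpha h_\alpha$. Now $(ii)$ follows from Corollary~\ref{cor:H}.

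Finally, $\phi\LL=\phi p-\sD e$ is a linear system for the coefficients of $\LL$ over the skew field in $(iii)$. It has only one solution over $F$, since $\Phi$ is injective. So that solution lies in this skew field.
\end{proof}

Part $(i)$ is a finite recipe for the quantum versions of Sklyanin's functions. Linear elimination among the cofactors produces in $I$ a monic polynomial of degree $g$, which is $\sigma\big(\prod_i(z-x_i)\big)$. It also produces an operator $p-A(z)$ with $\deg A<g$, and then $y_i=A(x_i)$.

Let $\Lambda$ be the coefficient of $z^{\tau_\infty-2}$ in the expansion of $\LL(z)$ at infinity. Call a realisation \emph{generic} if $K(\bar\Lambda)\neq0$ and, for each $i$, $K$ is non-zero on the coefficient of $(z-z_i)^{-\tau_i}$ in $\bar\LL(z)$. For $\deg\D\geq3$ the universal realisation is generic. So is its quotient in which $\tau_\infty=2$ and $\Lambda$ is a direct sum of Jordan blocks with distinct eigenvalues, as in \cite{VY}, written in a basis in which $e$ is cyclic.

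\begin{Theorem}\label{thm:complete}
A generic realisation satisfies \eqref{deg}, with $g=\frac12M(M-1)(\deg\D-2)$. Suppose in addition that $\tau_\infty\leq2$ and that $U_\hbar\to\A$ is surjective. Complete the $u_\alpha$ to a basis $\{u_\alpha,w_\beta\}$ of $W$, and write $\sD=\sum u_\alpha h_\alpha+\sum w_\beta c_\beta$. Let $\mathcal C\subset F$ be the skew field generated over $\CC(\hbar)$ by the $c_\beta$ and the entries of $C$.

Then the $c_\beta$ are central in $F$, and $\sigma$ extends to an isomorphism
\[
\Frac\big(\sW_g^{S_g}\otimes\mathcal C\big)\xrightarrow{\ \sim\ }F,\qquad\text{under which}\qquad -\sum_\beta H_\alpha(w_\beta)c_\beta\longmapsto h_\alpha.
\]
If $\tau_\infty=2$, then all of $\mathcal C$ is central.
\end{Theorem}

\begin{proof}
Put $l=\frac12M(M-1)$. By genericity, $B$ has a pole of order exactly $l\tau_i$ at $z_i$, and it grows exactly like $z^{l(\tau_\infty-2)}$. This gives the value of $g$. Give $\LL$ and $\partial_z$ weight one. The coefficient of $p^k$ in $\phi_a$ is then a differential polynomial of weight $M-1-k$ in the entries of $\LL$. So \eqref{deg} holds with $v_k=\chi^{k+1-M}$ and $d_k=(M-1-k)(\deg\D-2)$. Moreover, the entries of $C$ are polynomials in $\hbar$ and the $\Lambda_{ab}$ with $b<M$.

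We claim that for $\tau_\infty\leq2$ these $\Lambda_{ab}$ commute with $\sD$ and with $\sigma(\sF_g)$. If $\tau_\infty=2$ they are central. If $\tau_\infty=1$, then \eqref{rel} gives $[\Lambda_{ab},\LL]=\hbar[E_{ba},\LL]$, where the matrix unit $E_{ba}$ satisfies $eE_{ba}=0$. By Lemma~\ref{lem:cof}$(ii)$, the derivation $\ad\Lambda_{ab}$ kills $\sD$ and preserves $I$. It therefore kills the coordinates in Proposition~\ref{prop:rat}$(i)$, and the claim follows.

Expand $\phi_a$ in the basis $\{u_\alpha,w_\beta\}$. The coefficient of $w_\beta$ is a linear combination of entries of $C$, so it commutes with $\sD$. By \eqref{pol}, $c_\beta$ commutes with all coefficients of $\phi$. It also commutes with those of $\sD$, so it is central by Proposition~\ref{prop:rat}$(iii)$.

We thus have a homomorphism $\sW_g^{S_g}\otimes\mathcal C\to F$. Over $\CC(\hbar)$ the first factor is the ring of differential operators on a smooth connected affine variety, which is central simple. Hence the tensor product is simple and the homomorphism is injective. The tensor product is also Noetherian, so it has a skew field of fractions. That skew field is all of $F$, by Proposition~\ref{prop:rat}$(ii)$ and $(iii)$. The formula for $h_\alpha$ is Corollary~\ref{cor:H}.
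\end{proof}

\begin{Remark}
The case $\tau_\infty=1$ includes the original Gaudin model, with no constant term. There the non-central generators of $\mathcal C$ come from the global $\gl_M$ symmetry. Note also that in the universal realisation $\sigma$ commutes, by uniqueness, with the simultaneous rescaling of $\hbar$, $p$ and $\gl_M^\D$. Taking invariants of this rescaling sets $\hbar=1$, and places the separated variables in $\Frac U(\gl_M^\D)$.
\end{Remark}

\section{$(\gl_M,\gl_N)$-duality with ramified singularities}\label{sec:dual}

\subsection{The Lax matrix}

Let $M,N\geq2$ be coprime. We take $n=0$ and $\tau_\infty$ large, so that $W$ is the Weyl algebra and $\LL_{ab}(z)=\sum_{j\geq0}\ell_{ab}^jz^j$. Assign the weights
\[
|z|=M,\qquad|p|=N,\qquad|\hbar|=M+N,\qquad|\ell^j_{ab}|=N+b-a-Mj.
\]
The relations \eqref{rel} are homogeneous, and every $\ell^j_{ab}$ has weight less than $M+N$. So the $\ell^j_{ab}$ of negative weight span a Lie ideal, and those of weight zero are central modulo this ideal. Let $\A$ be the quotient of $U_\hbar$ in which the former are set to $0$ and the latter to $1$. By the Poincar\'e--Birkhoff--Witt theorem this is a positively graded realisation, and $\A_0$ is a polynomial ring in $\sum_b(N+b-1)=MN+\binom M2$ variables.

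The part of $\LL(z)$ with numerical coefficients is $\Gamma^N$, where $\Gamma=\sum_{a<M}E_{a+1,a}+zE_{1M}$. Its eigenvalues are the $M$ branches of $z^{N/M}$, so the singularity at infinity is ramified. The group $G$ of upper unitriangular complex matrices acts on $\A$ by conjugating $\LL$. The algebra of gauge invariant observables is
\[
\mathcal R_{M,N}=\A^G.
\]
It contains the coefficients of $\sD$, by Lemma~\ref{lem:cof}$(ii)$. (For similar reductions of $q$-deformed models see \cite{SZ}.)

Put $g=\frac12(M-1)(N-1)$. The monomials $p^kz^j$ with $k<M$ have distinct weights. By Sylvester's theorem on the semigroup generated by $M$ and $N$, every weight $\geq2g$ occurs, and exactly $g$ of these monomials have weight less than $2g$. Call the latter $u_1,\dots,u_g$, and let $U$ be their $\CC[\hbar]$-span. Let $m_a$ be the monomial of weight $2g+a-1$, and $w_\beta$ that of weight $MN-\beta$. The operator $\sD$ is homogeneous of weight $MN$, so
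\begin{equation}\label{DMN}
\sD=p^M-z^N+\sum_{\beta=1}^{M+N-1}w_\beta c_\beta+\sum_{\alpha=1}^gu_\alpha h_\alpha.
\end{equation}

The cofactor $\phi_a$ is homogeneous of weight $2g+a-1$. Hence $\phi_a\equiv\sum_{b\leq a}m_bC_{ba}$ modulo $U\otimes\A$, with $C_{aa}\in\CC$. To find $C_{aa}$, put $\hbar=0$, $\LL=\Gamma^N$ and $(z,p)=(t^M,t^N)$. Then $\phi$ is a left eigenvector of $\Gamma^N$ with eigenvalue $t^N$ and last entry $p^{M-1}$. It is thus proportional to $(1,t,\dots,t^{M-1})$, and $C_{aa}=1$.

So $C$ is upper unitriangular. The monomials $m_1,\dots,m_M$ are, in some order, $p^kz^{d_k}$ for $0\leq k<M$, and the $u_\alpha$ are the $p^kz^j$ with $j<d_k$. It follows that $B$ has degree $g$ and that \eqref{deg} holds.

\subsection{Gauge invariant observables}

Let $\mathcal H\subset\sF_g$ be the $\CC[\hbar]$-algebra generated by all $H_\alpha(w)$, $w\in W$. It depends only on $U$, and not on the chosen $\CC[\hbar]$-basis of $U$.

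\begin{Proposition}\label{prop:R}
The $c_\beta$ are central in $\mathcal R_{M,N}$, and $\sigma$ induces an isomorphism from the polynomial ring $\mathcal H[c_1,\dots,c_{M+N-1}]$ onto $\mathcal R_{M,N}$.
\end{Proposition}

\begin{proof}
Write $\mathcal R=\mathcal R_{M,N}$. An element $q\in G$ sends $C$ to $Cq^{-1}$. So $\tilde\phi=\phi C^{-1}$ and $\tilde\LL=C\LL C^{-1}$ have coefficients in $\mathcal R$, and
\begin{equation}\label{tilde}
\tilde\phi\,\tilde\LL=\tilde\phi\,p-\sD\,e.
\end{equation}
Classically, $\bar C$ is a $G$-valued function and $\operatorname{Spec}\A_0\cong G\times\{\bar C=1\}$. Hence $\A_0^G$ has transcendence degree $MN$, and it is generated by the coefficients of $\tilde\LL$ modulo $\hbar$. By induction on the weight, $\mathcal R$ is generated by $\hbar$ and the coefficients of $\tilde\LL$, and $\mathcal R/\hbar\mathcal R=\A_0^G$.

The operators $\tilde\phi_az^j$ have leading terms $m_az^j$. These run once through the monomials of order less than $M$ outside $U$. Dividing first by $\sD$ and then by these operators, we can reduce any $w\in W$ modulo $I$ to an element of $U\otimes\mathcal R$. By Corollary~\ref{cor:H}, $\sigma(\mathcal H)\subset\mathcal R$.

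Conversely, the same corollary puts the coefficients of $\tilde\phi$ and $\sD$ in the algebra generated by $\sigma(\mathcal H)$ and the $c_\beta$. Comparing the coefficients of the $m_az^j$ in \eqref{tilde} gives a unitriangular system for the coefficients of $\tilde\LL$. So that algebra is $\mathcal R$.

In particular, $\A_0^G$ is generated by the $\bar c_\beta$ and by symmetric rational functions of the classical separated variables. Since $MN=2g+(M+N-1)$, the $\bar c_\beta$ are algebraically independent over the field of all such functions.

We now show that $c_\beta$ is central. The coefficient of $w_\beta$ in $\phi_1=\tilde\phi_1$ is $0$ or $1$. By \eqref{pol}, $c_\beta$ commutes with the coefficients of $\phi_1$, as well as with those of $\sD$. The classical separated variables lie in the set $\bar\sD=\bar\phi_1=0$. This set is finite, because the leading forms $p^M-z^N$ and $m_1$ are coprime. So $\A_0^G$ is algebraic over the field generated by the coefficients of $\bar\sD$ and $\bar\phi_1$.

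Suppose that $\ad c_\beta$ is non-zero on $\mathcal R$. Divide it by the largest possible power of $\hbar$ and reduce modulo $\hbar$. We obtain a non-zero derivation of $\A_0^G$ which kills those coefficients. This is impossible in characteristic zero.

We therefore have a surjection $\mathcal H[c_1,\dots,c_{M+N-1}]\to\mathcal R$. Take a non-zero element of the kernel, scale it by a power of $\hbar$ so that the least valuation of a coefficient is zero, and reduce modulo $\hbar$. The result contradicts the independence of the $\bar c_\beta$.
\end{proof}

\subsection{Duality}

Write $\sD_{M,N}$ for the operator \eqref{DMN}. Choose $\omega\in\CC$ with $\omega^{M+N}=(-1)^M$. Let $\theta$ be the Fourier automorphism of $W$ given by $z\mapsto\omega p$, $p\mapsto-\omega^{-1}z$.

\begin{Theorem}\label{thm:dual}
There is an isomorphism of $\CC[\hbar]$-algebras $\Theta\colon\mathcal R_{M,N}\to\mathcal R_{N,M}$ such that
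\[
(\theta\otimes\Theta)(\sD_{M,N})=-\omega^N\,\sD_{N,M}.
\]
In particular, $\Theta$ identifies the Gaudin algebra of the $\gl_M$ model with that of the $\gl_N$ model.
\end{Theorem}

\begin{proof}
We mark the objects of the $\gl_N$ model by a prime. The two models have the same $g$, and $\theta$ takes the weights of the first to those of the second. Reordering a monomial in $z$ and $p$ produces extra monomials whose weight is lower by at least $M+N$. Hence
\[
\theta(U)=U',\qquad\theta(w_\beta)\equiv\epsilon_\beta w'_\beta\pmod{U'},\qquad\theta(p^M-z^N)=-\omega^N(p^N-z^M),
\]
for some $\epsilon_\beta\in\CC^\times$. The automorphism $w^{[i]}\mapsto\theta(w)^{[i]}$ of $\Frac\sW_g$ therefore maps $\mathcal H$ onto $\mathcal H'$. Using Proposition~\ref{prop:R}, extend it to an isomorphism $\Theta$ by $c_\beta\mapsto-\omega^N\epsilon_\beta^{-1}c'_\beta$.

For $w\in W$ put $\langle w\rangle=w-\sum_\alpha u_\alpha H_\alpha(w)\in W\otimes\mathcal H$. This depends only on $U$ and on the class of $w$ modulo $U$, and $(\theta\otimes\Theta)\langle w\rangle=\langle\theta w\rangle'$. By Corollary~\ref{cor:H},
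\[
\sD_{M,N}=\langle p^M-z^N\rangle+\sum_\beta\langle w_\beta\rangle c_\beta,
\]
and similarly for $\sD_{N,M}$. The result follows.
\end{proof}

For differential operators with numerical coefficients, this exchange of $M$ and $N$ is the $p$--$q$ duality of two-dimensional gravity \cite{FKN,LS}. In Theorem~\ref{thm:dual} the phase space is quantised as well.

\subsection{Example: the first Painlev\'e Hamiltonian}

For $(M,N)=(2,3)$ we have $g=1$ and $u_1=1$, so $\mathcal H$ is the Weyl algebra in one pair $x,y$. Both $\mathcal R_{2,3}$ and $\mathcal R_{3,2}$ are isomorphic to $\mathcal H[c_1,\dots,c_4]$. The one non-central Hamiltonian is
\[
h_1=x^3-y^2-c_1xy-c_2x^2-c_3y-c_4x.
\]
For $c_1=c_2=c_3=0$ this is the quantum Hamiltonian of the first Painlev\'e equation, with time $c_4$. Theorem~\ref{thm:dual} identifies its $2\times2$ and $3\times3$ quantum Lax descriptions.

\section{Hitchin systems}\label{sec:hitchin}

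\subsection{Quantum Hitchin Hamiltonians}

Let $X$ be a smooth connected projective curve of genus $\gamma\geq2$, with canonical bundle $\Omega$. Put $g=M^2(\gamma-1)+1$. Let $\mathcal U$ be the moduli space of stable bundles of rank $M$ and Euler characteristic one.

For a general Higgs bundle $(E,\varphi)\in T^*\mathcal U$, the space $H^0(E)$ is spanned by a nowhere vanishing section $s$. The vectors $s,\varphi s,\dots,\varphi^{M-1}s$ span the fibre of $E$ except at $g$ distinct points $x_i$. At $x_i$ the quotient by their span is a line, on which $\varphi$ acts by some $y_i\in T^*_{x_i}X$. The \emph{spectral transform} $(E,\varphi)\mapsto\{(x_i,y_i)\}$ is a birational map from $T^*\mathcal U$ to $(T^*X)^g/S_g$ \cite{ER2,GNR,Hu}.

Let $Y$ be a smooth irreducible stack containing a variety as a dense open subset. Write $F(Y)$ for the skew field of fractions of the differential operators on an affine open subset. It is filtered by order. For a left $D$-module $\mathcal G$ on $Y$, put $\mathcal G_\eta=F(Y)\otimes_D\mathcal G$. This \emph{generic fibre} is an exact functor.

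Fix a square root $\Omega^{1/2}$. An \emph{oper} is a differential operator $\Omega^{(1-M)/2}\to\Omega^{(1+M)/2}$ of order $M$ with symbol $1$. Opers form an affine space of dimension $g$. Trivialise $\Omega^{1/2}$ on an affine open subset $X^\circ$, and write the general oper as
\[
w_0+\sum_{\alpha=1}^gw_\alpha H_\alpha.
\]
Here the $H_\alpha$ are affine coordinates, and the symbols of $w_1,\dots,w_g$ form a basis of $\bigoplus_{j=1}^MH^0(\Omega^j)$. Put $Z=\CC[H_1,\dots,H_g]$. Let $\mathcal P$ be the quotient of $D_{X^\circ}\otimes_\CC Z$ by the left ideal generated by this operator.

Let $\mathrm{Bun}$ be the stack of rank $M$ bundles. The Hecke functor $\Hk$ takes $D$-modules on $\mathrm{Bun}$ to $D$-modules on $\mathrm{Bun}\times X^\circ$. At $(E,x)$ it integrates over the projective space of bundles $E^+\supset E$ with $E^+/E\cong\CC_x$.

We use derived $!$-pull-backs and de Rham direct images, and we suppress cohomological shifts. All direct images below are along maps of finite type whose relative automorphism groups are unipotent. Base change and the projection formula hold for such maps \cite{DG}.

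\begin{Theorem}[Beilinson--Drinfeld \cite{BD}, Bezrukavnikov--Travkin \cite{BT}]\label{thm:BD}
Let $\mathcal K$ be the canonical bundle of $\mathrm{Bun}$. The algebra $Z$ acts on the $D$-module $\mathcal N=D\otimes\mathcal K^{-1/2}$ by right multiplication by the quantum Hitchin Hamiltonians. There is a $Z$-linear isomorphism $\Hk(\mathcal N)\cong\mathcal N\boxtimes_Z\mathcal P$.
\end{Theorem}

For $GL_M$ this is \cite[Theorem~1]{BT}, in the form for families which its proof establishes. That paper uses the opposite modifications; the two versions are exchanged by $E\mapsto E^*$. Over $\mathcal U$ the module $\mathcal N$ is pulled back from the moduli space. Trivialising $\mathcal K^{1/2}$ on an open subset, we regard the $H_\alpha$ as elements of $F(\mathcal U)$.

\subsection{Fourier transforms}

We use the tower of Drinfeld and Laumon \cite{Dr,La}. For $1\leq m\leq M$, let $\B_m$ be the stack of rank $m$ bundles of Euler characteristic $g-m^2(\gamma-1)$. Let $\B'_m$ be the stack of such bundles with a section. We require the section to have no zeros if $m\geq2$, and only simple zeros if $m=1$.

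For $m\geq2$, the map $(E,s)\mapsto E'=(E/s)\otimes\Omega$ makes $\B'_m$ the stack over $\B_{m-1}$ of extensions of $E'\otimes\Omega^{-1}$ by $\OO_X$. Hence $\B'_m$ is smooth and irreducible. The stack $\B'_M$ is birational to $\mathcal U$, and $\B'_1$ is open in $X^g/S_g$. Thus
\[
F(\B'_M)=F(\mathcal U),\qquad F(\B'_1)=F(X^g)^{S_g}.
\]
Serre duality pairs an extension with a section $s'$ of $E'$. This defines a function $f_m$ on $\B'_m\times_{\B_{m-1}}\B'_{m-1}$. Let $\Four_m$ be the functor from $D$-modules on $\B'_m$ to $D$-modules on $\B'_{m-1}$ with kernel $e^{f_m}$.

\begin{Lemma}\label{lem:four}
There are order preserving isomorphisms $\iota_m\colon F(\B'_m)\to F(\B'_{m-1})$, and natural $\iota_m$-semilinear isomorphisms $\mathcal G_\eta\cong(\Four_m\mathcal G)_\eta$ on cohomology. The composite
\[
\iota=\iota_2\cdots\iota_M\colon F(\mathcal U)\longrightarrow F(X^g)^{S_g}
\]
induces the spectral transform on symbols.
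\end{Lemma}

\begin{proof}
Let $T$ be an affine open subset of the coarse moduli space of stable bundles in $\B_{m-1}$. Let $S\to T$ be the corresponding $\CC^\times$-gerbe, which is open in $\B_{m-1}$. These bundles have slope greater than $3(\gamma-1)\geq2\gamma-1$, so they are globally generated and have $H^1=0$. Their sections form a vector bundle $V$ on $S$, of some rank $r\geq2$. Over $S$, the stack $\B'_m$ is $V^*$ and $\B'_{m-1}$ is dense and open in $V$. So $\Four_m$ is there the ordinary Fourier transform, which is exact, followed by restriction.

Since $\CC^\times$ acts on $V$ by scalars, this is a Radon transform between dual projective bundles (cf.\ \cite{Br}). \'Etale locally on $T$, a $D$-module $\mathcal G$ on $V^*$ is a module $\bigoplus_j\mathcal G_j$ over $\mathbb D=D_T\otimes D(\CC^r)$, on which the Euler field $\epsilon$ acts by the degree $j$. Its transform is the same module, with new Euler field $-\epsilon-r$.

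Let $A_j$ be the degree zero part of $\mathbb D$ modulo $\epsilon-j$. This is the algebra of differential operators on the line bundle $\OO(j)$. The natural map from $\Frac A_j\otimes_{A_j}\mathcal G_j$ to the generic fibre of $\mathcal G\otimes\OO(j)$ is bijective. Indeed, both sides are right exact, and the map is an isomorphism of one-dimensional spaces for the generators $\mathbb D/\mathbb D(\epsilon-j')$.

The two skew fields in the lemma are thus $\Frac A_0$ and $\Frac A_{-r}$, and the two generic fibres are those of $\mathcal G$ and $\mathcal G\otimes\OO(-r)$. Intrinsically, $\OO(-r)$ is the relative canonical bundle of the projective bundle, so this description descends to $T$. A rational section of that line bundle gives the required isomorphisms. They preserve order, because $A_j$ is generated by $D_T$ and $\gl_r$, and the Fourier transform preserves $\gl_r$ up to constants.

It remains to compute symbols. A covector to $\B'_m$ at $(E,s)$ is a map $\varphi\colon E\to(E/s)\otimes\Omega$. On symbols, $\iota_m$ is the Legendre transform: $\varphi$ corresponds to $\varphi'$ when their pull-backs to the fibre product differ by $\pm df_m$. Restricting to the fibres of $V^*$ gives $s'=\pm\varphi s$. The sign is immaterial, since $s'$ can be rescaled, so we take $s'=\varphi s$.

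Let $m\geq3$, and use local frames of $E$ beginning with $s$ and a lift of $s'$. A tangent vector to the fibre product is given by a cocycle $a$ in $\operatorname{End}E$ whose first two columns vanish, except for the entry $a_{12}$. The value of $df_m$ on it is the class of $a_{12}$ in $H^1(\Omega)$. If $a'$ and $\varphi'$ are the maps induced on $E'$, then
\[
\tr(a\varphi)=a_{12}+\tr(a'\varphi').
\]
So the Legendre transform of $\varphi$ is the induced map $\varphi'$.

Let $m=2$, and let $x$ be a zero of $s'$. Choose a local coordinate $t$ at $x$ and a local frame $s,v$ of $E$. Replacing $v$ by $tv/(t-\delta)$ moves the zero by $\delta$. It does not change the preimage in $E$ of the subsheaf generated by $s'$, so it does not change $f_2$. The cocycle of this deformation is $\operatorname{diag}(0,1/t)$. With the appropriate sign convention for the residue pairing, the momentum conjugate to $x$ is therefore $\varphi_{22}(x)$, the eigenvalue of $\varphi$ on $(E/s)_x$.

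Composing these steps, we divide $E$ successively by $s,\varphi s,\dots,\varphi^{M-1}s$, and record the support of the last quotient and the action of $\varphi$ on it. This is the spectral transform.
\end{proof}

\subsection{Separated equations}

Let $X_d$ be the space of $d$-tuples of distinct points of $X^\circ$. Let $\mathcal Y_d\to X_d$ be the stack of bundles $E$ with a complete flag of subbundles $E_j$, together with isomorphisms
\[
E_j/E_{j-1}\cong\Omega^{1-j}\quad(j<M),\qquad E/E_{M-1}\cong\Omega^{1-M}(x_1+\dots+x_d).
\]
Each extension $E_{j+1}/E_{j-1}$ gives a class in $H^1(\Omega)=\CC$; for $j=M-1$ we first pull it back to $\Omega^{1-M}$. Let $f$ be the sum of these classes. For $\mathcal G$ on $\mathrm{Bun}$, let $\Wh_d(\mathcal G)$ be the direct image to $X_d$ of the pull-back of $\mathcal G$ to $\mathcal Y_d$, twisted by $e^f$.

The next lemma is the simplest case of the geometric Casselman--Shalika formula \cite{FGV}. We include the proof because our modules are not holonomic.

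\begin{Lemma}\label{lem:CS}
Over $X_{d+1}$ there is a natural isomorphism $\Wh_d(\Hk\mathcal G)\cong\Wh_{d+1}(\mathcal G)$.
\end{Lemma}

\begin{proof}
By base change, the left hand side is a direct image from the stack of points of $\mathcal Y_d$ with a modification $E\subset E^+$ at $x=x_{d+1}$. Stratify this stack by the least $j$ for which $E_j$ is not saturated in $E^+$. The open stratum $j=M$ is $\mathcal Y_{d+1}$, with the same function $f$.

On a stratum with $j<M$, fix $E^+$, its saturated flag $E^+_i$, and the identifications of the graded pieces. The possible $E$ are the kernels of the linear forms on the fibre $(E^+/E^+_{j-1})_x$ which extend a fixed non-zero form on $(E^+_j/E^+_{j-1})_x$. They form an affine space, along which the pull-back of $\mathcal G$ is constant.

Neither $E_j$ nor $E/E_j$ depends on the form. The class of $E_{j+1}/E_{j-1}$ changes by the residue of a simple pole, proportional to the change of the form on $(E^+_{j+1}/E^+_j)_x$. So $f$ is a non-constant affine function on this space, and the direct image from the stratum is zero.
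\end{proof}

The symbols of the $w_\alpha$ are linearly independent. So, as in \eqref{H}, the system
\begin{equation}\label{ER}
w_0^{(i)}+\sum_{\alpha=1}^gw_\alpha^{(i)}h_\alpha=0,\qquad i=1,\dots,g,
\end{equation}
has a unique solution in $F(X^g)$, and this solution is $S_g$-invariant. Here $w^{(i)}$ acts on the $i$th factor of $X^g$.

\begin{Theorem}\label{thm:hitchin}
There is an order preserving isomorphism of skew fields $F(\mathcal U)\to F(X^g)^{S_g}$ which induces the spectral transform on symbols, and which takes the quantum Hitchin Hamiltonians $H_\alpha$ to the solution $h_\alpha$ of \eqref{ER}.
\end{Theorem}

\begin{proof}
We compute $\Wh_g(\mathcal N)$ in two ways. The stack $\mathcal Y_g$ is the pull-back to $X_g$ of
\[
\B'_M\times_{\B_{M-1}}\B'_{M-1}\times\dots\times_{\B_1}\B'_1,
\]
and $f=\sum_mf_m$. By base change and the projection formula, $\Wh_g$ is the composite of pull-back to $\B'_M$, the functors $\Four_M,\dots,\Four_2$, and pull-back to $X_g$. By Lemma~\ref{lem:four}, the generic fibre of the cohomology of $\Wh_g(\mathcal N)$ is $F(X^g)$, with $H_\alpha$ acting by right multiplication by $\iota(H_\alpha)$.

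On the other hand, $\mathcal N\boxtimes_Z\mathcal P$ is the cokernel of the endomorphism $w_0+\sum w_\alpha H_\alpha$ of $\mathcal N\boxtimes D_{X^\circ}$. This operator is monic, so it is injective on $\mathcal G\boxtimes D_{X^\circ}$ for any $\mathcal G$ with an action of $Z$. Theorem~\ref{thm:BD} and Lemma~\ref{lem:CS} therefore give $Z$-linear isomorphisms
\[
H^\bullet\Wh_{d+1}(\mathcal N)\cong H^\bullet\Wh_d(\mathcal N)\boxtimes_Z\mathcal P
\]
over $X_{d+1}$. By induction, $H^\bullet\Wh_g(\mathcal N)$ is generated over $D_{X_g}$ by the elements $v\otimes1\otimes\dots\otimes1$ with $v\in H^\bullet\Wh_0(\mathcal N)$. Each of these satisfies the oper equation in all $g$ variables.

One of these generators must have a non-zero image $u$ in the generic fibre $F(X^g)$. Then
\[
w_0^{(i)}u+\sum_\alpha w_\alpha^{(i)}\,u\,\iota(H_\alpha)=0,\qquad i=1,\dots,g.
\]
By the uniqueness in \eqref{ER}, $u\,\iota(H_\alpha)u^{-1}=h_\alpha$. In particular the $h_\alpha$ commute. Conjugation by $u$ does not change orders or symbols. It remains to check that it preserves $F(X^g)^{S_g}$.

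Let $\pi\in S_g$ be a transposition. Both $\iota(H_\alpha)$ and $h_\alpha$ are symmetric, so $c=\pi(u)u^{-1}$ commutes with all $h_\alpha$. The symbols of the $h_\alpha$ define a Lagrangian fibration of an open subset of $(T^*X)^g$. Its general fibre is open in $\Sigma^g$, for a smooth connected spectral curve $\Sigma$, and is thus irreducible. The symbol of $c$ is constant along these fibres, so it is the symbol of a rational function of the $h_\alpha$.

Subtract this function from $c$ and repeat. We find that $c$ agrees with symmetric elements up to arbitrarily negative order, so $\pi(c)=c$. Then $u=\pi(cu)=c^2u$, whence $c=\pm1$. So conjugation by $u$ commutes with $S_g$, and $a\mapsto u\,\iota(a)u^{-1}$ is the required isomorphism.
\end{proof}

\begin{Remark}
Enriquez and Rubtsov \cite[Section~1.3]{ER2} conjectured such an isomorphism between the completions of the two skew fields with respect to order. Theorem~\ref{thm:hitchin} gives it before completion. They write the degree of the bundles as $g$, which differs from our convention by tensoring with $\Omega^{(M-1)/2}$. The theorem concerns curves without marked points, and we have not treated marked points in positive genus.
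\end{Remark}

\end{document}
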